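\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\db}{\bar\partial}
\newcommand{\ds}{\bar\partial_S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\begin{center}
{\LARGE\bf A differential characterization of analytic sheaves\\[4pt] on closed subsets of a complex manifold}
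\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Résumé.} Nous étendons le théorème de Pali sur les faisceaux $\db$-cohérents à tout fermé d'une variété complexe sur lequel le lemme de Dolbeault vaut pour les jets de Whitney. Sur une hypersurface strictement pseudoconvexe de $\C^n$, l'énoncé correspondant est vrai pour les résolutions de longueur au plus $n-3$, et faux pour la longueur $n-2$.

\medskip
\noindent{\bf Abstract.} Pali proved that, on a complex manifold, a sheaf of smooth modules with finite free local resolutions and an integrable $(0,1)$-connection comes from a coherent analytic sheaf. We extend this theorem to every closed subset on which the scalar Dolbeault lemma holds for Whitney jets. This covers domains with weakly pseudoconvex boundary, arbitrary convex sets, singular analytic sets and smooth families. We then treat strictly pseudoconvex hypersurfaces of $\C^n$, where the lemma fails in top degree. There the theorem holds for resolutions of length at most $n-3$ and fails for length $n-2$. In particular, CR vector bundles on five-dimensional strictly pseudoconvex hypersurfaces are locally trivial.

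\section{Introduction}

Let $\cG$ be a sheaf of $C^\infty$-modules on a complex manifold, with finite free local resolutions and a $(0,1)$-connection of square zero. Pali \cite{Pa} showed that the kernel of the connection is a coherent analytic sheaf, from which $\cG$ is recovered by extension of scalars. The locally free case is the theorem of Koszul and Malgrange \cite{KM}. Pali's proof is a Nash--Moser iteration on shrinking balls. Block \cite{Bl} and Bondal--Rosly \cite{BR} later solved the same local problem on a polydisc, one variable at a time.

We ask what happens when the data are given only on a closed set. Some special cases are known. Vector bundles at a strictly pseudoconvex boundary were treated by Donaldson \cite{Do} and Teleman \cite{Te}, and Catlin \cite{Ca} proved the related Newlander--Nirenberg theorem at a smooth pseudoconvex boundary. Yu \cite{Yu} treated the formal neighbourhood of a complex submanifold. Our Theorem 1 shows that Pali's theorem holds on any closed set on which the linear scalar equation $\db u=f$ is locally solvable. We assume no regularity of the set and no estimate for the solutions.

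The basic closed set that does not have this property is a strictly pseudoconvex hypersurface of $\C^n$. Webster \cite{We} proved that CR vector bundles on it are locally trivial if $n\ge4$. His method needs a local homotopy formula, which does not exist for $n=3$ by Nagel and Rosay \cite{NR}; to our knowledge this case has remained open. Our Theorem 2 gives the exact range of lengths of resolutions for which Pali's theorem holds on such a hypersurface. The range includes vector bundles for $n=3$.

For Theorem 1 we construct a reproducing kernel for a superconnection, of the kind that Andersson \cite{An} calls a weight. It shows that the highest cohomology group is generated by a single Banach space, and a form of Nakayama's lemma then makes this group vanish. The use of nuclearity to obtain finiteness goes back to Cartan--Serre and Kiehl--Verdier \cite{KV}, and we were guided by the relation between dualizable and perfect complexes in Clausen--Scholze \cite{CS}. For Theorem 2 we cut the hypersurface into a one-parameter complex family of spheres. We show by unique continuation in the parameter that the obstruction to filling these spheres vanishes, and then apply Theorem 1 on the pseudoconvex side. The scalar model of this step is the holomorphic moment argument for $\db_b$ in degree $n-2$; see Henkin \cite{He} and \cite[Chapter 11]{ChS}.

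\section{$\db$-coherent sheaves on closed sets}

Let $X$ be a complex manifold of dimension $n$ and $K\subset X$ a closed set. A smooth function is \emph{flat} on $K$ if it vanishes there with all its derivatives. We write $\cE_K^{0,q}$ for the sheaf on $K$ of smooth $(0,q)$-forms of $X$ modulo flat ones, and $\cE_K=\cE_K^{0,0}$ for the sheaf of Whitney jets. The operator $\db$ acts on these sheaves. Its kernel in $\cE_K$ is denoted by $\cO_K$. For the closure of a smoothly bounded domain, $\cO_K$ consists of the holomorphic functions that are smooth up to the boundary. For a complex submanifold it is the formal completion of $\cO_X$.

\begin{defi}
The set $K$ has the \emph{Dolbeault property} at $x\in K$ if the complex of germs $(\cE^{0,\bullet}_{K,x},\db)$ is exact in positive degrees.
\end{defi}

A connection on an $\cE_K$-module $\cG$ is an additive map $\db:\cG\to\cG\otimes\cE_K^{0,1}$ satisfying the Leibniz rule. It extends to $\cG\otimes\cE_K^{0,\bullet}$, and it is \emph{integrable} if $\db^2=0$. A local resolution of length $m$ is an exact sequence
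$$0\to\cE_K^{p_m}\to\dots\to\cE_K^{p_0}\to\cG\to0$$
on an open subset of $K$.

\begin{theorem}
Suppose that $K$ has the Dolbeault property at every point. Let $\cG$ be a sheaf of $\cE_K$-modules with an integrable connection $\db$ and with local resolutions of finite length. Then:
\begin{enumerate}
\item[(a)] $\Ker\db$ has finite free local $\cO_K$-resolutions of the same lengths, which remain exact after tensoring with $\cE_K$;
\item[(b)] multiplication $(\Ker\db)\otimes_{\cO_K}\cE_K\to\cG$ is an isomorphism of sheaves with connection;
\item[(c)] the complex $\cG\otimes\cE_K^{0,\bullet}$ is a resolution of $\Ker\db$.
\end{enumerate}
\end{theorem}

For $K=X$ this is Theorem 1 of \cite{Pa}. Following that paper, call the pairs $(\cG,\db)$ above \emph{$\db$-coherent}. The functor $\Ker\db$ is an equivalence between their category and that of the $\cO_K$-modules described in (a), and (c) gives
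$$H^q(K,\Ker\db)\cong H^q\big(\Gamma(K,\cG\otimes\cE_K^{0,\bullet})\big).$$

The hypothesis on $K$ is known in the following cases.
\begin{itemize}
\item $K$ is the closure of a domain with smooth pseudoconvex boundary. Each boundary point has a boundary neighbourhood shared with an arbitrarily small smooth pseudoconvex subdomain \cite{Be}. On that subdomain $\db$ is solvable smoothly up to the boundary by Kohn \cite{Ko1}.
\item Each point has arbitrarily small compact neighbourhoods $K'\subset K$ with the following property: for some $\nu$ and all small $\varepsilon$, a pseudoconvex open set lies between the $\varepsilon^\nu$-neighbourhood and the $\varepsilon$-neighbourhood of $K'$ (Dufresnoy \cite{Du}). This includes all closed convex sets. Among them is $\C^a\times\R^b$, which corresponds to smooth families. By the \L ojasiewicz inequality it also includes all analytic sets and analytic polyhedra.
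\end{itemize}

The Dolbeault property is necessary for the version of the theorem for complexes (Proposition \ref{main}). For the closure of a smoothly bounded domain, the conclusion of Theorem 1 holds for all $\cG$ if and only if the boundary is pseudoconvex (\S\ref{sharp}).

\section{Proof of Theorem 1}

Write $\cR=\cE_K^{0,\bullet}$, and let $\cA$ be the kernel of $\db$ in $\cR^0$. Lemmas \ref{lift}, \ref{nec}, \ref{ind} and the fifth step are algebraic. They apply equally when $\cR$ is the tangential Cauchy--Riemann complex of a hypersurface. Tensor products and commutators of graded objects obey the usual sign rule.

\subsection{First step: local form of the integrability condition}

Let $E=E^{-m}\oplus\dots\oplus E^0$ be a finite-dimensional graded vector space, and give $V=\cR\otimes E$ its total degree. A \emph{superconnection of length $m$} is an operator
$$D=\db+\omega,\qquad \omega=\omega_0+\omega_1+\dots+\omega_{m+1},\qquad D^2=0,$$
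where $\omega_j$ is a $j$-form with values in the endomorphisms of $E$ of degree $1-j$. The next lemma is the first step of \cite{Pa}.

\begin{lemma}\label{lift}
Let $(\cR^0\otimes E,\omega_0)\to\cG$ be a resolution of a sheaf with integrable connection. Locally, $\omega_0$ extends to a superconnection $D$ for which the augmentation $(V,D)\to(\cG\otimes\cR,\db)$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
By freeness and exactness, the connection lifts successively to connections $\db+\omega_1$ on the terms of the resolution, compatible with $\omega_0$. Suppose that $j\ge1$ and that the square of $\db+\omega_0+\dots+\omega_j$ begins with a term $\Theta$ of form degree $j+1$. The Bianchi identity gives $[\omega_0,\Theta]=0$. So the coefficients of $\Theta$ are chain maps of degree $1-j$ of the resolution. For $j=1$ they induce zero on $\cG$, by integrability. They are therefore null-homotopic in all cases, and we choose $\omega_{j+1}$ with $\Theta=-[\omega_0,\omega_{j+1}]$. The augmentation is a chain map, and it is a quasi-isomorphism in each form degree because $\cR^q$ is free over $\cR^0$.
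\end{proof}

\subsection{Second step: the differential problem}

A \emph{gauge} is an $\cR$-linear automorphism of $V$ of degree zero, defined near a given point $x$. Consider the problem
\begin{equation}
\text{find a gauge $g$ such that } g^{-1}Dg=\db+\varphi,\ \text{ with $\varphi$ of form degree $0$.}\tag{S}
\end{equation}
For a solution, $D^2=0$ says that $\varphi^2=0$ and that $\varphi$ has entries in $\cA$.

\begin{prop}\label{main}
Problem {\rm(S)} is solvable at $x$ for every superconnection if and only if $K$ has the Dolbeault property at $x$.
\end{prop}

Necessity follows from the next lemma. Sufficiency is proved in the fourth step.

\begin{lemma}\label{nec}
If {\rm(S)} is solvable at $x$ in all lengths $\le m$, then $\cR_x$ is exact in degrees $1,\dots,m+1$.
\end{lemma}

\begin{proof}
Let $\alpha$ be a closed $q$-form, $1\le q\le m+1$. Let $E$ have a basis $e,e'$ of degrees $0$ and $1-q$, and put $De=\alpha e'$, $De'=0$. A solution of (S) provides a cocycle $fe+ue'$ of degree $0$ with $f(x)\ne0$. Then $\db f=0$ and $\alpha=\db(-u/f)$.
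\end{proof}

\begin{lemma}\label{ind}
Suppose that every $e\in E^0$ is the value at $x$ of the $E^0$-component of a cocycle $s_e$ of degree $0$. Then, after a gauge, $De=0$ for all $e\in E^0$. Moreover, {\rm(S)} is solvable for $D$ if it is solvable for the quotient $V/(\cR\otimes E^0)$.
\end{lemma}

\begin{proof}
Take the gauge that sends $e$ to $s_e$ on a basis of $E^0$ and fixes $E^{<0}$. Next extend a solution for the quotient by the identity on $E^0$. The only terms of the new $\omega$ that are not seen in the quotient map $E^{<0}$ to $\cR\otimes E^0$. They have total degree one, so they have form degree zero.
\end{proof}

After a shift of degrees the quotient has length $m-1$, or is zero if $m=0$. It is therefore enough to construct the cocycles $s_e$ for every superconnection.

\subsection{Third step: parameters and Koszul complexes}

Take $x=0\in\C^n$. The letter $B$ denotes an open ball centred at $0$ of radius less than one. Let $V(B)$ be the space of sections over $K\cap B$, and $Z^q(B)$ the space of cocycles of degree $q$. These are nuclear Fréchet spaces. We write $H^q(V)$ for the cohomology of germs at $0$, and put
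$$V_{\le k}(B)=Z^k(B)\oplus\bigoplus_{j<k}V^j(B).$$

We use the following facts about the completed projective tensor product of Fréchet spaces \cite{Tr}. It preserves surjections. Each of its elements is a sum $\sum\lambda_jv_j\otimes t_j$ with $\sum|\lambda_j|<\infty$ and with bounded sequences $v_j$, $t_j$. It agrees with the injective tensor product when one factor is nuclear, and then preserves injections and kernels. If $Z$ is nuclear and $Y$ is a Banach space with dual $Y'$, then $Z\hot Y'$ is the space of continuous linear maps $Y\to Z$.

\begin{lemma}\label{red}
Suppose that $H^j(V)=0$ for $j>k$. Let $P$ be a graded Fréchet space. Suppose that the spaces $V(B)\hot P$ carry a differential $D+D'$ compatible with restriction, where $D'$ preserves the $V$-degree. Let $\eta\in V(B)\hot P$ be such that $(D+D')\eta$ has no component of $V$-degree $>k$. Then, after shrinking $B$, there is $\xi$ with components of $V$-degree $\ge k$ such that
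$$\eta-(D+D')\xi\in V_{\le k}(B)\hot P.$$
\end{lemma}

\begin{proof}
Let $j>k$, and let $B_l\subset B$ be balls shrinking to $0$. The Fréchet spaces
$$F_l=\{(s,u)\in Z^j(B)\times V^{j-1}(B_l):\ s=Du\text{ on }B_l\}$$
map to $Z^j(B)$, and their images cover it. By the theorems of Baire and Banach, one of these maps is onto. It remains onto after tensoring with $P$. Hence every $D$-closed element of $V^j(B)\hot P$ is $D$-exact on a smaller ball.

If the highest $V$-degree occurring in $\eta$ is $j\ge k$, the corresponding component is $D$-closed. If $j>k$, write it as $D\xi$, subtract $(D+D')\xi$ from $\eta$, and repeat.
\end{proof}

Let $V^*$ be the dual complex of $V$ over $\cR$, so that $V\otimes_\cR V^*=\End_\cR V$. By Whitney's spectral theorem \cite{Ma}, $V(B)\hot V^*(B)$ is the space of Whitney forms on $(K\times K)\cap(B\times B)$ with values in $E\otimes E^*$. We denote the two variables by $z$ and $w$. Let $\Lambda$ be the exterior algebra on generators $\theta_1,\dots,\theta_n$ of degree $-1$.

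\begin{lemma}\label{kos}
The following chain maps are surjective and have acyclic kernels.
\begin{enumerate}
\item[(a)] The map $\mu:\Lambda\otimes V(B)\hot V^*(B)\to(\End_\cR V)(B)$ that sets $\theta=0$ and pulls back to the diagonal. Here the differential includes the Koszul differential $\theta_j\mapsto z_j-w_j$.
\item[(b)] The map $\Lambda\otimes V(B)\to(E,\omega_0(0))$ that sets $\theta=0$ and pulls back to the origin. Here the Koszul differential is $\theta_j\mapsto z_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Put $\zeta=z-w$, and let $\Delta$ be the diagonal. By Borel's lemma, Taylor expansion in $\zeta,\bar\zeta$ maps the source of $\mu$ onto the complex of formal series in $\zeta,\bar\zeta,d\bar\zeta,\theta$ with coefficients in $(\End_\cR V)(B)$.

The kernel of this expansion consists of the Whitney forms whose jets vanish on $\Delta\cap(K\times K)$. A point $(z,w)\in K\times K$ lies within $|\zeta|$ of this intersection, so $\Delta$ and $K\times K$ are regularly situated. By \L ojasiewicz's gluing theorem \cite[Chapter I]{Ma}, Whitney jets on two such sets that agree on the intersection define a Whitney jet on the union. Thus every element of the kernel has a representative that is flat on $\Delta$. Multiplication by $\beta=\sum\bar\zeta_j\theta_j/|\zeta|^2$ is therefore defined on the kernel. Its commutator with the differential is $1+\db\beta$, which is invertible because $\db\beta$ is nilpotent. So the kernel is acyclic.

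In the formal complex, give weight one to each of $\zeta_j,\bar\zeta_j,d\bar\zeta_j,\theta_j$. The differential does not lower the weight, and $\mu$ is the projection to weight zero. The graded piece of weight $l\ge1$ is the tensor product of $(\End_\cR V)(B)$ with the weight $l$ part of $\C[\zeta,\theta]\otimes\C[\bar\zeta,d\bar\zeta]$. The latter is acyclic, by the exactness of the Koszul complex and the polynomial Poincaré lemma. The filtration is complete, so the part of positive weight is acyclic.

(b) Use the same argument with $\zeta=z$ and Taylor expansion at the origin.
\end{proof}

\subsection{Fourth step: vanishing of cohomology and solution of (S)}

Assume that $K$ has the Dolbeault property at $0$. We show that $H^q(V)=0$ for $q\ge1$ by descending induction. This is clear for $q>n$. Fix $q\ge1$, and suppose that $H^j(V)=0$ for $j>q$. We write $s\sim s'$ if $s-s'$ is $D$-exact on some ball.

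\medskip\noindent\emph{A reproducing kernel.}
By Lemma \ref{kos}(a) there is a cocycle $\kappa$ of degree $0$ with $\mu(\kappa)=1$. Apply Lemma \ref{red} in the variable $z$, with $k=q$. After shrinking $B$ we obtain a cocycle
$$\kappa\in\Lambda\otimes V_{\le q}(B)\hot V^*(B)$$
such that $\mu(\kappa)$ is homotopic to the identity.

Write $\kappa=\sum\lambda_jv_j\otimes t_j$ with $\sum|\lambda_j|<\infty$, where the $v_j\in V_{\le q}(B)$ are homogeneous and bounded and the $t_j\in\Lambda\otimes V^*(B)$ are bounded. The monomials $z^\alpha$ form a bounded set in $C^\infty(B)$, so the elements $z^\alpha v_j$ and $z^\alpha Dv_j$ form a bounded set. In each degree $p\le q$, their closed absolutely convex hull is the unit ball of a Banach space $Y^p\subset V^p(B)$. The operators $D$ and $z_i$ act boundedly on $Y^\bullet$, and $Y^q\subset Z^q(B)$. The series for $\kappa$ converges in $\Lambda\otimes Y^\bullet\hot V^*(B)$. Its sum is a cocycle there, because this complex injects into the previous one.

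Put $Y=Y^q$, and let $\sigma\in Z^q(B)\hot Y'$ represent the inclusion of $Y$ into $Z^q(B)$.

\medskip\noindent\emph{The cocycle $\sigma$ generates all cocycles.}
Let $P$ be a Fréchet space, $B'\subset B$, and $s\in Z^q(B')\hot P$. We claim that, on a smaller ball $B''$,
\begin{equation}\label{gen}
s\sim\sigma\cdot a\qquad\text{for some }a\in\cA(B'')\hot Y\hot P,
\end{equation}
where the dot contracts $Y'$ with $Y$.

Pair $\kappa$ with $s$ in the variable $w$. This gives a cocycle $\kappa s$ of degree $q$ in $\Lambda\otimes Y^\bullet\hot\cR(B')\hot P$. By the Dolbeault property, Lemma \ref{red} applies to the scalar complex $\cR$ with $k=0$. So $\kappa s$ is cohomologous to an element $a$ of $\Lambda\otimes Y^\bullet\hot\cA(B'')\hot P$ of degree $q$. Since $\Lambda$ lies in degrees $\le0$ and $Y^\bullet$ in degrees $\le q$, the element $a$ involves only $Y^q$ and no $\theta_j$. Pulling back to the diagonal gives $\sigma\cdot a\sim\mu(\kappa)s\sim s$, which is \eqref{gen}.

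\medskip\noindent\emph{The cocycle $\sigma$ is exact.}
Since $E^q=0$, the complex $\Lambda\otimes V(B)$ of Lemma \ref{kos}(b) is exact in degree $q$. It remains so after tensoring with $Y'$. Hence $\sigma$ is the differential of an element $\eta$ of degree $q-1$. By Lemma \ref{red} with $k=q$, we may take $\eta=\eta_0+\sum\theta_i\sigma_i$ with $\sigma_i\in Z^q(B')\hot Y'$. Thus $\sigma\sim\sum z_i\sigma_i$.

By \eqref{gen} with $P=Y'$, we have $\sigma_i\sim\sigma\cdot a_i$. Map $Y\hot Y'$ to the Banach algebra $\End Y$ of bounded operators, and put $T=\sum z_ia_i\in\cA(B'')\hot\End Y$. Then
$$\sigma\cdot(1-T)=Du$$
near $0$, for some $u$. The jet $T$ is represented by a smooth $\End Y$-valued function that vanishes at $0$. So $1-T$ is invertible near $0$, and its inverse is again annihilated by $\db$. Hence $\sigma=D\big(u\cdot(1-T)^{-1}\big)$. Now \eqref{gen} with $P=\C$ gives $H^q(V)=0$, which completes the induction.

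\medskip\noindent\emph{Existence of sections.}
Let $e\in E^0$. By Lemma \ref{kos}(b), it lifts to a cocycle of degree $0$ in $\Lambda\otimes V(B)$. Apply Lemma \ref{red} with $k=0$. The correction $\xi$ has total degree $-1$ and $V$-degree $\ge0$, so it vanishes at $\theta=0$. We thus obtain an element of $Z^0(B')$ with value $e$. Lemma \ref{ind} and induction on the length finish the proof of Proposition \ref{main}.\qed

\subsection{Fifth step: end of the proof of Theorem 1}\label{fifth}

For later use, assume at first only that (S) is solvable at every point in all lengths $\le m$. Let $\cG$ have a local resolution of length $m$. After Lemma \ref{lift} and a gauge, we have a resolution $(\cR^0\otimes E,\varphi)$ of $\cG$ with entries in $\cA$, and chain maps
$$(\cA\otimes E,\varphi)\longrightarrow(\cR\otimes E,\db+\varphi)\longrightarrow(\cG\otimes\cR,\db).$$
The second map is a quasi-isomorphism. By Lemma \ref{nec}, $\cR/\cA$ has no cohomology in degrees $\le m+1$. Filtering by the degree in $E$, we see that $(\cR/\cA)\otimes E$ has none in degrees $\le1$. The composite map is therefore an isomorphism on cohomology in degrees $\le1$.

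It follows that $(\cA\otimes E,\varphi)$ is a resolution of $\Ker\db$. Tensoring it with $\cR^0$ gives back the resolution of $\cG$, which proves (a) and (b). Under the Dolbeault property, $\cR/\cA$ is acyclic. The composite is then a quasi-isomorphism, which proves (c).\qed

\medskip
The same argument recovers any $\cO_K$-module $\mathcal F$ as in (a) from $\mathcal F\otimes\cE_K$. This gives the equivalence of categories stated in Section 2.

\section{An integrability result on strictly pseudoconvex hypersurfaces}

Let $M$ be a smooth strictly pseudoconvex real hypersurface in a complex manifold of dimension $n$. We now let $(\cR,\db_b)$ be its tangential Cauchy--Riemann complex. Thus $\cR^0=C^\infty_M$, and $\cA$ is the sheaf of smooth CR functions. Connections and resolutions are defined as before.

\begin{theorem}
Let $n\ge3$, and let $\cG$ be a sheaf of $C^\infty_M$-modules with an integrable connection $\db_b$ and with local resolutions of length $m\le n-3$. Then $\Ker\db_b$ has finite free local $\cA$-resolutions of length $m$, and $(\Ker\db_b)\otimes_\cA C^\infty_M\to\cG$ is an isomorphism of sheaves with connection. For $m=n-2$ this conclusion fails, for a suitable $\cG$, at any given point of any such $M$.
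\end{theorem}

By \S\ref{fifth}, the positive statement follows once (S) is solved in lengths $\le n-3$. Put $N=n-1$. Adding zero spaces to $E$, we may assume that $m=N-2$.

\subsection{The slices}

Choose holomorphic coordinates $(z,c)\in\C^N\times\C$ in which
$$M=\{\rho=0\},\qquad\Omega=\{\rho<0\},\qquad\rho=\phi(z,s)-\im c,\qquad s=\re c,$$
where $\phi(0)=0$, $d\phi(0)=0$ and the real Hessian of $\phi$ is positive definite. We work on a cap $\{\im c<r\}$, and shrink $r$ as needed.

Let $\gamma(s)$ be the minimum point of $\phi(\cdot,s)$ and $\psi(s)$ the minimum value. Put
$$\zeta=z-\gamma(s),\qquad t=(\im c-\psi(s))^{1/2},\qquad\Gamma=M\cap\{\zeta=0\}.$$
The complement of the curve $\Gamma$ in $M$ is the union of the slices $S_c\subset\C^N$ on which $c$ is constant and $t>0$. In the variable $\xi=\zeta/t$ these form a family of compact strictly convex hypersurfaces, smooth in $(s,t)$ up to $t=0$. All norms on slices refer to this rescaled family, and $\|\cdot\|_c$ is the $L^2$ norm.

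Call a family of tangential forms on the slices \emph{regular} if it is smooth in $(\xi,s,t)$ up to $t=0$. Call it \emph{flat} if it also vanishes there to infinite order. Smooth forms on $M$ restrict to regular families. The flat families are exactly the restrictions of the forms that are flat on $\Gamma$.

In the coordinates $(z,s)$ on $M$ we have
$$\db_b=\sum d\bar z_j\wedge L_j,\qquad L_j=\partial_{\bar z_j}+b_j\partial_s,\qquad b_j=-i\phi_{\bar z_j}/(1+i\phi_s).$$
The fields $L_j$ commute, and $|b|\asymp|\zeta|\asymp t$. The field $L=\sum\bar b_jL_j/(2|b|^2)$ satisfies $L\bar c=1$. We write $d\bar c$ for $\db_b\bar c$, so that forms on the slices are forms on $M\setminus\Gamma$ modulo $d\bar c$. Let $\ds$ be the tangential operator of the slices. The Lie derivative $\cL=[\db_b,\iota_L]$ acts on slice forms and commutes with $\ds$. Its coefficients become regular after multiplication by a power of $t$.

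Let $dz=dz_1\wedge\dots\wedge dz_N$. For a slice form $\alpha$ of the top degree $N-1$ we have
\begin{equation}\label{der}
\frac{\partial}{\partial\bar c}\int_{S_c}\alpha\wedge dz=\int_{S_c}\cL\alpha\wedge dz .
\end{equation}
Indeed, integration over the fibres commutes with $d$, and $d(\alpha\wedge dz\wedge dc)=d\bar c\wedge\iota_L\db_b\alpha\wedge dz\wedge dc$. The remaining term $\ds\iota_L\alpha$ integrates to zero.

We recall the standard theory of $\ds$ on a compact strictly convex hypersurface of $\C^N$, $N\ge2$; see \cite{Ko2}, \cite{He} and \cite[Chapters 8, 9, 11]{ChS}. The operator $\ds$ has closed range in $L^2$. Let $G$ be its minimal solution operator, extended by zero on the orthogonal complement of the range. Then
$$\ds G+G\ds=1-p,\qquad G^2=Gp=pG=0,$$
where $p$ is the orthogonal projection onto the harmonic forms. These consist of the space $H$ of CR functions and a space $H'$ of forms of degree $N-1$. In Sobolev norms,
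\begin{equation}\label{sub}
\|Gf\|_{W^{k+1/2}}+\|G^*f\|_{W^{k+1/2}}\le C_k\|f\|_{W^k}\qquad(k\ge0).
\end{equation}
The constants depend on bounds for the derivatives of a defining function, a lower bound for the Levi form, and the $L^2$ norm of $G$. Henkin's integral solution bounds this last norm uniformly on our family. Hence \eqref{sub} is uniform in $(s,t)$.

\begin{lemma}\label{green}
The operator $G$ preserves regular families and flat families. The commutator $[\cL,G]$ acts on each slice separately, with $L^2$ norm $O(t^{-A})$ for some $A$.
\end{lemma}

\begin{proof}
Trivialize the family smoothly and unitarily. If a prime denotes a second value of the parameters, and $R=\ds'-\ds$, then
$$G'-G=-G'RG+G'G'^*R^*(1-\ds G)+(1-G'\ds')R^*G^*G .$$
This is the usual perturbation identity for generalized inverses. It follows from $G=GG^*\ds^*=\ds^*G^*G$ and $\ds^*(1-\ds G)=(1-G\ds)\ds^*=0$. Together with \eqref{sub}, it shows that $G$ is Lipschitz in the parameters, and then differentiable to every order, with a finite loss of derivatives at each order. So $G$ preserves regularity. It preserves flatness because it commutes with $t$.

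Apply the derivation $[\cL,\cdot]$ to the same relations and to $\ds G\ds=\ds$. Since $[\cL,\ds]=0$, we obtain
$$[\cL,G]=GG^*[\cL,\ds^*](1-\ds G)+(1-G\ds)[\cL,\ds^*]G^*G .$$
The operator $\cL$ has scalar principal symbol and projects to $\partial_{\bar c}$. Therefore $[\cL,\ds^*]$ is a first order differential operator along the slices, with coefficients regular up to a power of $t$. The operators $\ds G$ and $G\ds$ are orthogonal projections. By \eqref{sub}, $G^*G$ maps $L^2$ to $W^1$, and by duality $GG^*$ maps $W^{-1}$ to $L^2$. The bound follows.
\end{proof}

\subsection{The obstruction on a slice}

\begin{lemma}\label{formal}
After a gauge, $\omega_j$ is flat on $\Gamma$ for every $j\ge1$, and $\omega_0$ is as small as we wish.
\end{lemma}

\begin{proof}
Expand in $\zeta,\bar\zeta$ with coefficients smooth in $s$, and give weight one to $\zeta_j$, $\bar\zeta_j$ and $d\bar z_j$. Since $b$ vanishes on $\Gamma$, the operator $\db_b$ is $\db_\zeta=\sum d\bar z_j\wedge\partial_{\bar\zeta_j}$ plus terms that raise the weight.

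Among the terms of $\omega_1+\omega_2+\cdots$ of least weight $l$, let $\alpha$ be the part of highest form degree $j$. The component of $D^2=0$ of weight $l$ and form degree $j+1$ reads $\db_\zeta\alpha=0$. Hence $\alpha=\db_\zeta\eta$ with $\eta$ of weight $l$. The gauge $1-\eta$ removes $\alpha$. The other terms it changes have higher weight, or weight $l$ and form degree $j-1$. The product of these successive gauges converges formally, and Borel's lemma realizes it by a smooth gauge. Finally, rescaling the spaces $E^i$ by constants makes $\omega_0$ small.
\end{proof}

We may thus assume that $G\omega$ and $\omega G$ have $L^2$ norms at most $1/2$ on all slices of the cap. The inverse $U=(1+G\omega)^{-1}$ satisfies $U=1-G\omega U$, so it is uniformly bounded on each $W^k$ by \eqref{sub}. The resolvent identity then shows that $U$ preserves regular and flat families. The same holds for $(1+\omega G)^{-1}=1-\omega UG$. On the slices put
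$$D_S=\ds+\omega,\qquad I=(1+G\omega)^{-1}p,\qquad\Pi=p(1+\omega G)^{-1},\qquad Q=p\omega I=\Pi\omega p .$$
These are the operators of the homological perturbation lemma, and they satisfy
\begin{equation}\label{hpl}
D_SI=IQ,\qquad\Pi D_S=Q\Pi,\qquad GI=0,\qquad\Pi G=0 .
\end{equation}
For the first identity, $I=p-G\omega I$ gives $D_SI=Q+G\ds\omega I$. Since $\ds\omega=-\omega D_S$, this says that $(1+G\omega)D_SI=Q$. The second identity follows in the same way from $\Pi=p-\Pi\omega G$. The last two follow from $G^2=Gp=pG=0$.

Because $m=N-2$, the harmonic forms of total degrees $0$ and $1$ are $H\otimes E^0$ and $H'\otimes E^{-m}$. The obstruction to the existence of cocycles on $S_c$ is therefore the operator
$$Q_c:H\otimes E^0\longrightarrow H'\otimes E^{-m}.$$
Now $\omega_0$ vanishes on $E^0$ and has no component with values in $E^{-m}$. So Lemma \ref{formal} shows that the following operators have $L^2$ norms $O(t^l)$ for every $l$:
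\begin{equation}\label{small}
\begin{gathered}
\omega I=(1+\omega G)^{-1}\omega p\ \text{ on }H\otimes E^0,\qquad Q_c,\\
\Pi\omega=p\omega(1+G\omega)^{-1}\ \text{ on forms of total degree }0.
\end{gathered}
\end{equation}

\begin{lemma}\label{eq}
There are operators $B_0$ on $H\otimes E^0$ and $B_1$ on $H'\otimes E^{-m}$, acting slice by slice, with the following properties. The quantity $\lambda(c)=\|B_0\|+\|B_1\|$ is $O(t^l)$ for every $l$. If $h$ and $h'$ are holomorphic near the cap of $\overline\Omega$, with values in $E^0$ and $(E^{-m})^*$ respectively, then
$$\frac{\partial}{\partial\bar c}\int_{S_c}h'\cdot Qh\wedge dz=\int_{S_c}h'\cdot(QB_0-B_1Q)h\wedge dz .$$
\end{lemma}

\begin{proof}
The operator $[D,\iota_L]=\cL+a$, where $a=\iota_L\omega$ is flat, commutes with $D_S$. By \eqref{hpl}, the operator $\nabla=\Pi(\cL+a)I$ commutes with $Q$.

In total degree $0$ we have $\Pi\cL p=p\cL p$, because $G$ vanishes on functions. In total degree $1$ we have $p\cL I=p\cL p$, because the image of $G$ has no component of top form degree. Substitute $I=p-G\omega I$ in the first case and $\Pi=p-\Pi\omega G$ in the second. This gives $\nabla=p\cL p+B_i$ in degree $i$, with
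$$B_0=\Pi aI-\Pi[\cL,G]\omega I,\qquad B_1=\Pi aI+\Pi\omega[\cL,G]I .$$
The bound on $\lambda$ follows from Lemma \ref{green} and \eqref{small}.

Since $\cL h=0$, the identity $\nabla Qh=Q\nabla h$ reads $p\cL(Qh)=(QB_0-B_1Q)h$. Finally use \eqref{der}, the equation $\cL h'=0$, and the fact that $\ds$-exact forms pair to zero with $h'dz$.
\end{proof}

\subsection{Vanishing of the obstruction}

In this subsection the constants $C$ and $A$ do not change when the cap is shrunk.

\begin{lemma}\label{ext}
Let $h$ be a smooth CR function on a slice $S_{c_0}$, with parameter $t_0$. There are functions $h_\varepsilon$, holomorphic near the cap of $\overline\Omega$, that converge uniformly to $h$ on $S_{c_0}$ as $\varepsilon\to0$ and satisfy
$$\|h_\varepsilon\|_c\le C(tt_0)^{-A}|c-c_0|^{-1/4}\|h\|_{c_0}.$$
\end{lemma}

\begin{proof}
For $x\in M$ and $y\in\overline\Omega$ put $\Phi(x,y)=\sum_{j=1}^n\partial_j\rho(x)(x_j-y_j)$. Strict convexity gives
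$$\re\Phi(x,y)\gtrsim-\rho(y)+|x-y|^2 .$$
Also $\Phi(x,y)+\Phi(y,x)=O(|x-y|^2)$, so $|\Phi(x,y)|\asymp|\Phi(y,x)|$ on $M\times M$.

The Cauchy--Leray formula in $\C^N$ expresses the holomorphic extension of $h$ to the interior of its slice as
$$\tilde h(y)=\int_{x\in S_{c_0}}h(x)\,\Phi(x,y)^{-N}\,\nu(x),$$
where $\nu$ is a constant multiple of $\partial_z\rho\wedge(\db_z\partial_z\rho)^{N-1}$. The same integral defines a holomorphic function on $\Omega$. Let $o=(\gamma(\re c_0),c_0)$, and put $h_\varepsilon(y)=\tilde h\big((y+\varepsilon o)/(1+\varepsilon)\big)$. For $x\in S_{c_0}$ we have $\re\Phi(x,o)\asymp|\Phi(x,o)|\asymp t_0^2$, and hence $|\Phi(x,y)+\varepsilon\Phi(x,o)|\gtrsim|\Phi(x,y)|$. For $y\in S_c$, the kernel of $h\mapsto h_\varepsilon$ is therefore bounded by
$$C|\Phi(x,y)|^{-N}\le C'|c-c_0|^{-1/4}\,|\Phi(x,y)|^{-N+1/8}.$$

Fix $x$. On the rescaled slice $S_c$ we have $\Phi(x,\cdot)=tt_0\ell$, where $\ell$ is complex affine, $|\nabla\ell|\asymp1$ and $\re\ell\ge0$. By strict convexity, the set $\{|\ell|<\delta\}$ lies within $C\sqrt\delta$ of the minimum point of $\re\ell$. Near that point $\im\ell$ is a coordinate on the slice. So this set has measure $O(\delta^N)$, and the integral of $|\Phi(x,y)|^{-N+1/8}$ in $y$ is $O((tt_0)^{-N})$. By symmetry the same bound holds for the integral in $x$. Schur's test finishes the proof.
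\end{proof}

\begin{prop}\label{van}
We have $Q_c=0$ for all $c$ near $0$.
\end{prop}

\begin{proof}
Fix $c_0$. Let $h$ and $h'$ be smooth CR functions of norm one on $S_{c_0}$, with values in $E^0$ and $(E^{-m})^*$. Put
$$f(c)=\int_{S_c}h'_\varepsilon\cdot Qh_\varepsilon\wedge dz .$$
This function is flat along the curve $\im c=\psi(\re c)$, and we extend it by zero below the curve. Lemmas \ref{eq} and \ref{ext} give, with a larger $A$,
\begin{align*}
|f(c)|&\le C(tt_0)^{-A}|c-c_0|^{-1/2}\|Q_c\|,\\
|\partial_{\bar c}f(c)|&\le C(tt_0)^{-A}|c-c_0|^{-1/2}\lambda(c)\|Q_c\| .
\end{align*}

Let $\chi=\chi(\im c)$ be a cut-off function equal to $1$ for $\im c\le r/2$ and to $0$ for $\im c\ge3r/4$. Put $v=r/2-\im c$. For $\tau>0$, the function $\chi fe^{\tau(ic+r/2)}$ has compact support, and its exponential factor is holomorphic with modulus $e^{\tau v}$. Apply the Cauchy--Pompeiu formula to it at $c_0$, let $\varepsilon\to0$, and take the supremum over $h$ and $h'$. The inner product with a smooth element of $H'$ is the pairing with $h'\,d\xi$ for a smooth CR function $h'$ of comparable norm. So the supremum of $\lim|f(c_0)|$ is comparable to $t_0^N\|Q_{c_0}\|$. Enlarging $A$ again, we obtain
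$$\chi(c_0)\,t_0^{A}\|Q_{c_0}\|e^{\tau v(c_0)}\le C\int t^{-A}\big(|\partial_{\bar c}\chi|+\chi\lambda\big)\|Q_c\|\,e^{\tau v}\,\frac{|dc\wedge d\bar c|}{|c-c_0|^{3/2}} .$$

Let $F(\tau)<\infty$ be the supremum of the left side over $c_0$. The kernel $|c-c_0|^{-3/2}$ is integrable, $t^{-A}\|Q_c\|$ is bounded, and $v\le0$ on the support of $\partial_{\bar c}\chi$. Thus
$$F(\tau)\le C_r+C'\sup_{\im c<r}\big(t^{-2A}\lambda\big)\,F(\tau),$$
where $C_r$ is independent of $\tau$, and $C'$ is independent of $\tau$ and $r$. On the cap we have $t\le\sqrt r$. By Lemma \ref{eq}, we can fix $r$ so small that the coefficient of $F(\tau)$ on the right is at most $1/2$. Then $F(\tau)\le2C_r$ for every $\tau$, which forces $Q_c=0$ wherever $v>0$.
\end{proof}

\subsection{Extension to the pseudoconvex side}

For a constant vector $e\in E^0$, the family $Ie-e=-UG\omega e$ is flat. By \eqref{hpl} and Proposition \ref{van}, $D_SIe=0$. Apply the argument of Lemma \ref{ind} to $D_S$. The successive quotients have length less than $N-2$, so their obstruction operators have target zero, and the same construction applies to them. We obtain a gauge on the slices, equal to $1$ up to a flat term, that transforms $D_S$ into $\ds+\varphi$. Lift it to a gauge on $M$ of the same kind. In this gauge
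$$D=\db_b+\varphi+d\bar c\wedge(a_0+\dots+a_m),$$
where $a_j$ is a flat slice form of degree $j$.

Let $j$ be the largest index with $a_j\ne0$. Then $D^2=0$ gives $\ds a_j=0$. If $j\ge1$, we have $a_j=\ds Ga_j$, because $j\le N-2$. The gauge $1+d\bar c\wedge Ga_j$ removes $a_j$ and otherwise changes only $a_{j-1}$. After finitely many such steps,
$$D=\db_b+\varphi+a_0\,d\bar c .$$
Here $\varphi$ and $a_0$ are matrices of smooth functions on $M$ that are CR on each slice. Moreover $a_0$ is flat on $\Gamma$, and so is $\db_b\varphi$, because $D^2=0$.

\begin{lemma}
Let $f$ be smooth on $M$ and CR on each slice, with $\db_bf$ flat on $\Gamma$. Then its holomorphic extension $\hat f$ to the interiors of the slices is smooth on $\overline\Omega$ near $0$.
\end{lemma}

\begin{proof}
If $f$ vanishes to order $l\ge0$ on $\Gamma$, its leading Taylor term is annihilated by $\db_\zeta$. So this term is $\sum_{|\alpha|=l}f_\alpha(s)\zeta^\alpha$. Extend $f_\alpha$ and $\gamma$ from the curve $\im c=\psi(s)$ to smooth functions $\tilde f_\alpha(c)$ and $\tilde\gamma(c)$ whose $\bar c$-derivatives are flat on that curve. Subtracting $\sum\tilde f_\alpha(c)(z-\tilde\gamma(c))^\alpha$ from $f$ preserves the hypotheses, raises the order of vanishing, and changes $\hat f$ by a smooth function.

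We may therefore assume that $f$ is $t^l$ times a regular family, with $l$ as large as we wish. On each slice $\hat f$ solves the Dirichlet problem with data $f$, and the solution depends smoothly on the rescaled domain. So $\hat f$ is $t^l$ times a smooth function of $(\xi,s,t)$. Each derivative in the coordinates $(z,c)$ costs at most a factor $t^{-2}$. Hence all derivatives of $\hat f$ are bounded on the convex set $\Omega$ near $0$.
\end{proof}

Put $\widehat D=\db+\hat\varphi+\hat a_0\,d\bar c$. The curvature of $\widehat D$ consists of a function and a multiple of $d\bar c$. Their coefficients are holomorphic in $z$. They vanish on $M$, because $D^2=0$ and $L\varphi=\partial_{\bar c}\hat\varphi$ there. Hence they vanish identically, and $\widehat D$ is a superconnection on the convex set $\overline\Omega$. Proposition \ref{main} solves (S) for $\widehat D$ at $0$. Restricting the solution to $M$ solves (S) for $D$, and \S\ref{fifth} gives the positive part of Theorem 2.

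\subsection{Sharpness}\label{sharp}

Let $\mathcal Q=C^\infty_M/(z_2,\dots,z_N)$ and $M'=M\cap\{z_2=\dots=z_N=0\}$. As in the proof of Lemma \ref{kos}, the Koszul complex is a resolution of $\mathcal Q$, of length $n-2$, and $\mathcal Q=C^\infty_{M'}[[\bar z_2,\dots,\bar z_N]]$. The hypersurface $M'\subset\C^2$ is strictly pseudoconvex. So Lewy's nonsolvability theorem \cite{AH} gives a smooth function $f$ for which $L_1u=f$ has no smooth solution near $0$ in $M'$.

Extend $f$ to $M$, and put $\tilde f=\sum_\beta(-\bar z)^\beta L_2^{\beta_2}\cdots L_N^{\beta_N}f/\beta!\in\mathcal Q$, where $\beta$ runs over the multi-indices with $\beta_1=0$. Then $L_j\tilde f=0$ for $j\ge2$, so $\alpha=\tilde f\,d\bar z_1$ is closed. Therefore
$$(u,w)\longmapsto(\db_bu-w\alpha,\ \db_bw)$$
is an integrable connection on $\cG=\mathcal Q^2$. If its kernel generated $\cG$ at $0$, it would contain a germ $(u,w)$ with $w(0)\ne0$. This would give $L_1(u/w)=f$ on $M'$, a contradiction. The proof of Theorem 2 is complete.\qed

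\medskip
The same construction applies to the closure $K$ of a smoothly bounded domain whose Levi form has a negative eigenvalue at $0$. Choose coordinates in which $K'=K\cap\{z_3=\dots=z_n=0\}$ is a transverse and strictly pseudoconcave section. By \cite{AH}, $K'$ carries a germ of closed $(0,1)$-form $\alpha$ that is not exact. With $\mathcal Q=\cE_K/(z_3,\dots,z_n)$ we obtain a $\db$-coherent sheaf that is not generated by its kernel. This proves the assertion at the end of Section 2.

We do not know whether, on an arbitrary closed set, exactness of the scalar complex in degrees $1,\dots,m+1$ suffices for resolutions of length $m$. The proof of Theorem 2 uses the embedding of $M$, and it does not decide the local embedding problem for abstract CR manifolds of dimension five.

\end{document}
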